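\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Singularity of harmonic measures]{Harmonic measures in quarter-pinched negative curvature are singular, with one exception}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A closed connected $C^\infty$ Riemannian manifold $M$ of negative curvature is \emph{strictly quarter-pinched} if, after rescaling, its sectional curvatures lie in $[-\beta^2,-1]$ for some $\beta<2$. Let $X$ be its universal cover. The sphere at infinity $\partial X$ carries two geometric measures: the \emph{visual measure} $\lambda_{vis}$, which is the image of Lebesgue measure on a unit tangent sphere, and the \emph{Patterson--Sullivan measure} $\lambda_{PS}$. They correspond to the Liouville measure and to the measure of maximal entropy of the geodesic flow. Brownian motion on $X$, or a random walk on a cocompact group of isometries, converges almost surely to a point of $\partial X$. The law of this point is its \emph{harmonic measure}.

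For Brownian motion, Sullivan \cite{Su} conjectured that the harmonic measure can be equivalent to $\lambda_{vis}$ only when $M$ is locally symmetric. The same statement for $\lambda_{PS}$ is known as Kaimanovich's conjecture. Both hold for surfaces, by work of Katok \cite{Kat} and Ledrappier \cite{Le} which relies on conformal uniformization. In higher dimensions, local symmetry is known under the stronger hypothesis that horospheres have constant mean curvature \cite{FL,BFL,BCG}.

For random walks, Furstenberg \cite{Fu} constructed walks on lattices whose harmonic measure is absolutely continuous. Their step distributions have infinite support. The \emph{singularity conjecture}, formulated by Kaimanovich and Le Prince \cite{KL}, predicts that finite support forces singularity. It fails for dense subgroups of $SL_2(\R)$ \cite{BPS,Bo}, and holds for non-uniform Fuchsian lattices \cite{GL,BHM}. For cocompact Fuchsian and Kleinian groups it has been verified for particular families of groups and walks, notably by Kosenko and Tiozzo \cite{KT} and by Bogachev, Kosenko and Tiozzo \cite{BKT}. An analogue for word metrics was proved in \cite{GMM}.

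We approach both problems through an idea of Tsujii and Zhang \cite{TZ}. To prove exponential mixing of three-dimensional Anosov flows, they approximate the temporal distance function on small rectangles by a finite-dimensional space of \emph{templates}. These record the position of the stable leaves along an unstable leaf, and they are polynomial either everywhere or nowhere. Templates have since been applied to smooth conjugacies in \cite{GLR}. Here we \emph{count} them. Each measure above has its own cross ratio, which plays the role of the temporal distance, and we ask how many templates are needed to describe it to a given precision. A harmonic measure needs fewer than a geometric one, except for Brownian motion in constant curvature.

\subsection{Main results}

Throughout, $M$ is strictly quarter-pinched and has dimension $d+1\ge2$.

\begin{thm}\label{thm walk}
Let $\Gamma$ be a discrete group of isometries of $X$ which contains $\pi_1(M)$ with finite index. Let $\mu$ be a finitely supported probability measure whose support generates $\Gamma$ as a semigroup. Then the harmonic measure of the $\mu$-random walk is singular with respect to $\lambda_{vis}$ and $\lambda_{PS}$.
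\end{thm}

By Selberg's lemma, this includes all cocompact lattices of real hyperbolic space. In particular it proves the singularity conjecture for all cocompact Fuchsian and Kleinian groups. No symmetry of $\mu$ is assumed.

The second result proves the conjectures of Sullivan and Kaimanovich for strictly quarter-pinched manifolds.

\begin{thm}\label{thm brown}
Suppose that $\dim M\ge3$, and let $\nu$ be the harmonic measure of Brownian motion on $X$. Then the following are equivalent:
\begin{enumerate}
\item $\nu$ is not singular with respect to $\lambda_{vis}$;
\item $\nu$ is not singular with respect to $\lambda_{PS}$;
\item $M$ has constant curvature.
\end{enumerate}
\end{thm}

In constant curvature the three measures coincide, so only the implications towards (3) need proof. The pinching is used in an essential way. We prove nothing about more weakly pinched metrics, or about lattices in other Lie groups. Both theorems are deduced at the end of Section \ref{sec naim}.

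\subsection{Plan of the proof}

Section \ref{sec basic} collects facts about the geodesic flow. In Section \ref{sec naim} we attach a kernel on pairs of boundary points to each measure, and consider its $k\times k$ minors on a rectangle which shrinks exponentially with a parameter $n$. We state two propositions. Proposition \ref{prop lower} gives minors of size at least $\exp(-Ck^{1+1/\varkappa}n)$ for the geometric kernels, where $\varkappa=d$ in constant curvature and $\varkappa=2d-1$ otherwise. Proposition \ref{prop upper} gives an incompatible upper bound for the harmonic kernels.

In Section \ref{sec templates} we construct the template of the stable bundle, which is now matrix-valued, and study the linear relations among its entries. Lemmas \ref{lem template} and \ref{lem zeroone} adapt the normalization and the dichotomy of \cite{TZ}. The new point is that the relations are parallel along both invariant foliations.

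In Section \ref{sec free} we show that a single relation forces constant curvature. In variable curvature, therefore, the graph of the template lies in no hypersurface.

In Section \ref{sec lower} we use this to treat the slopes of the leaves as free variables. We replace true leaves by artificial ones, taken from the Zariski closure of the jets of the true leaves, and make them all pass through one point. The minors can then be computed. This proves Proposition \ref{prop lower}.

Section \ref{sec upper} proves Proposition \ref{prop upper} by iterating the Caccioppoli inequality over thin layers. Such an iteration gives low-rank approximations of Green functions in \cite{BH}. We follow Gram determinants of harmonic functions, as in \cite{Kl}, to obtain the exponent we need. Two algebraic lemmas are proved in the appendices. For hyperbolic lattices, only Sections \ref{sec naim}, \ref{sec model}, \ref{sec upper} and Appendix \ref{app a} are required.

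\section{Basic properties of the geodesic flow}\label{sec basic}

The curvature lies in $[-\beta^2,-1]$ with $\beta<2$. If it is constant, we take it to be $-1$. The volume entropy $h$ satisfies $d\le h\le\beta d<2d$, and $h=d$ in constant curvature.

Let $\phi^t$ be the geodesic flow, $f=\phi^1$, and $\alpha$ the contact form. The bundles $E^s,E^u$ are Lagrangian in $(\ker\alpha,d\alpha)$. Equivariant objects on $SX$ are also regarded as objects on $SM$. On $SM$, the map $f$ is topologically mixing and every leaf of $W^s$ or $W^u$ is dense. In the horospherical metrics,
\begin{equation}\label{eq rates}
e^{t}|x|\le|D\phi^tx|\le e^{\beta t}|x|,\qquad x\in E^u,\ t\ge0 .
\end{equation}
The flip $v\mapsto-v$ exchanges stable and unstable objects.

By \cite{HP}, $E^s$ and $E^u$ are $C^1$. Hence $\partial X$ is a $C^1$ manifold and $\lambda_{vis}$ is in its Lebesgue class. The space $\cO$ of oriented geodesics of $X$ is a $C^\infty$ symplectic manifold. The backward and forward endpoints identify it, in a $C^1$ way, with $\partial^2X=\{(\xi,\eta):\xi\ne\eta\}$.

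Since $\beta<2$, there are \emph{normal coordinates} \cite{GK,Kal}. These are $C^\infty$ diffeomorphisms $\Phi_v:E^u_v\to W^u(v)$, continuous in $v$ for the $C^\infty_{loc}$ topology, such that
\begin{enumerate}
\item $\Phi_v(0)=v$ and $D\Phi_v(0)=\mathrm{Id}$;
\item $\phi^t\circ\Phi_v=\Phi_{\phi^tv}\circ D\phi^t$;
\item $\Phi_w^{-1}\circ\Phi_v$ is affine for $w\in W^u(v)$.
\end{enumerate}
Thus unstable leaves, and likewise stable leaves, are affine spaces.

We define a parallel transport $\Pi_{v,w}:E^u_v\to E^u_w$. For $w\in W^u(v)$ it is the affine one. For $w\in W^s(v)$ it is the derivative of the weak stable holonomy. In both cases $\Pi$ commutes with $Df$. In a local $C^1$ trivialization, it differs from the identity by at most a constant times the leafwise distance. In the stable case this holds because holonomies are given by flows of $C^1$ vector fields.

We use two further results.

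\begin{thm}[\cite{BFL,BCG}; \cite{Gh} for surfaces]\label{thm rigid}
If $E^s$ is $C^\infty$, then $M$ is locally symmetric. Under our pinching assumption, it therefore has constant curvature.
\end{thm}

\begin{thm}[Journ\'e \cite{Jo}]\label{thm journe}
A function which is locally uniformly $C^\infty$ along the unstable leaves and along the weak stable leaves is $C^\infty$.
\end{thm}

Our conventions are as follows.
\begin{itemize}
\item $C$ and $c$ are positive constants whose values may change.
\item $\B_R$ is the closed ball of radius $R$ about the origin, and $\B=\B_1$.
\item $\Poly^j$ denotes scalar or vector polynomials of degree at most $j$. Distances between functions are measured in $C^0(\B)$.
\item For a linear map $A$, we write $A_*$ for its action on symmetric squares.
\end{itemize}

\section{The Na\"im kernel and its minors}\label{sec naim}

\subsection{Green function}
We treat the two processes together. For Brownian motion, the state space is $X$ with a base point $o$, and we put $\Gamma=\pi_1(M)$ and $\cL=-\Delta$. For the random walk, the state space is $\Gamma$, which we map to $X$ by the orbit of $o$. We also write $o$ for its identity element, and put
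\[
\cL=I-P,\qquad Pu(z)=\sum_s\mu(s)u(zs).
\]
In both cases $\cL$ has a bounded inverse on $L^2$, whose kernel is the Green function $G$. For the walk, Kesten's theorem for the symmetrization of $\mu$ shows that the numerical radius of $P$, and so its spectral radius, is less than $1$. Put $G_1=\min(G,1)$. Then $G_1(o,\cdot)$ and $G_1(\cdot,o)$ belong to $L^2$.

The following facts are standard. See \cite{An,AS,Kai} for Brownian motion and \cite{An,INO,Gou} for random walks. We write $\bar X=X\cup\partial X$.
\begin{enumerate}
\item[(G1)] If $U\subset\partial X$ and $V\subset\bar X$ are disjoint compact sets, there is $C$ such that, for $z\in V$ and $y$ close to $U$,
\[
G(z,y)\le CG_1(z,o)G(o,y),\qquad G(y,z)\le CG(y,o)G_1(o,z).
\]
This is Ancona's inequality combined with Harnack's.
\item[(G2)] The Martin and Na\"im kernels
\[
\cK(z,\eta)=\lim_{y\to\eta}\frac{G(z,y)}{G(o,y)},\qquad
\Theta(\xi,\eta)=\lim_{x\to\xi,\ y\to\eta}\frac{G(x,y)}{G(x,o)G(o,y)}
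\]
exist. The function $\cK(\cdot,\eta)$ is harmonic, and $\Theta$ is positive and continuous on $\partial^2X$.
\item[(G3)] The harmonic measure $\nu$ is $\Gamma$-ergodic and has full support, and $d\gamma_*\nu/d\nu=\cK(\gamma o,\cdot)$. The corresponding statements hold for the harmonic measure $\check\nu$ of the reversed process.
\end{enumerate}

\subsection{Invariant currents}
By (G2) and (G3), the measure $\Theta\,d\check\nu\,d\nu$ on $\partial^2X$ is $\Gamma$-invariant. Let $\lambda$ be $\lambda_{PS}$ or $\lambda_{vis}$. The Bowen--Margulis current, respectively the symplectic volume of $\cO$, has the form $\cE\,d\lambda\,d\lambda$ with $\cE$ positive and continuous. In the first case $\cE(\xi,\eta)=e^{2h(\xi|\eta)_o}$, where $(\xi|\eta)_o$ is the Gromov product. We call $\cE$ the \emph{kernel of $\lambda$}.

\begin{lemma}\label{lem hopf}
If $\nu$ is not singular with respect to $\lambda$, then on every product of disjoint open sets, $\Theta/\cE$ is a positive continuous function of $\xi$ times a positive continuous function of $\eta$.
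\end{lemma}

\begin{proof}
The two currents define flow-invariant probability measures $m_\nu$ and $m_\lambda$ on $SX/\Gamma$, and $m_\lambda$ is ergodic. Whether a vector is forward generic for $m_\lambda$ depends only on its forward endpoint. The set of such endpoints is $\Gamma$-invariant and has full $\lambda$-measure. So it has positive, and hence full, $\nu$-measure. Birkhoff's theorem gives $m_\nu=m_\lambda$, so the currents are proportional. Thus $\Theta/\cE$ is a density of one product measure with respect to another. It is a product almost everywhere, and everywhere by continuity and full support.
\end{proof}

\subsection{A criterion for singularity}
Let $\gamma\in\pi_1(M)$ have translation length at least $2$. Let $U_+$ and $U_-$ be disjoint compact neighborhoods in $\partial X$ of its attracting and repelling fixed points $\gamma^+$ and $\gamma^-$.

\begin{defi}
For a kernel $\cE$ on $\partial^2X$ and integers $k,n\ge1$, put
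\[
D_k(\cE,n)=\sup\big\{|\det(\cE(\xi_i,\eta_j))_{i,j\le k}|\ :\ \xi_i\in\gamma^{-n}U_-,\ \eta_j\in\gamma^nU_+\big\}.
\]
\end{defi}

\begin{prop}\label{prop lower}
Let $\cE$ be the kernel of $\lambda_{PS}$ or $\lambda_{vis}$. Put $\varkappa=d$ if the curvature is constant, and $\varkappa=2d-1$ otherwise. For any $\gamma$ and $U_\pm$ as above, there is $C$ such that, for infinitely many $k$,
\[
\liminf_{n\to\infty}\frac1n\log D_k(\cE,n)\ge-Ck^{1+1/\varkappa}.
\]
\end{prop}

\begin{prop}\label{prop upper}
Let $p>h$. For Brownian motion, assume also that $p>d+1$. There are $\gamma$, $U_\pm$ and $c>0$ such that, for all large $k$,
\[
\limsup_{n\to\infty}\frac1n\log D_k(\Theta,n)\le-ck^{1+1/(p-1)}.
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm walk} and \ref{thm brown}]
Suppose that $\nu$ is not singular with respect to $\lambda$. By Lemma \ref{lem hopf}, $D_k(\Theta,n)$ and $D_k(\cE,n)$ differ by a factor of at most $C^k$ for large $n$. The two propositions then give $\varkappa\le p-1$ for every admissible $p$.

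If the curvature is not constant, we can take $p<2d$. Indeed $h<2d$, and in Theorem \ref{thm brown} we also have $d+1<2d$. This contradicts $\varkappa=2d-1$. For a random walk in constant curvature we can take $d<p<d+1$, which contradicts $\varkappa=d$.
\end{proof}

\section{Templates and their relations}\label{sec templates}

\subsection{Construction of the template}
The Lagrangian complements of $E^u_w$ in $\ker\alpha_w$ form an affine space over $\Sym^2E^u_w$. One of them is $E^s_w$. Another is the vertical space $\mathcal V_w$ of the fibration $SX\to X$, which depends smoothly on $w$. Using the parallel transport along $W^u(v)$, we define a $C^1$ map
\[
a_v:E^u_v\to\Sym^2E^u_v,\qquad a_v(x)=E^s_{\Phi_v(x)}-\mathcal V_{\Phi_v(x)} .
\]

\begin{lemma}\label{lem template}
There are $C^\infty$ maps $s_v$, continuous in $v$ for the $C^\infty_{loc}$ topology, such that the \emph{templates} $\tau_v=a_v+s_v$ have the following property. Let $x_0\in E^u_v$ and $n\in\mathbb Z$, and put $v'=f^n\Phi_v(x_0)$ and $A=Df^n\circ D\Phi_v(x_0)$. Then
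\begin{equation}\label{eq zoom}
\tau_v(x_0+A^{-1}x)=A_*^{-1}\tau_{v'}(x)+P(x),\qquad P\in\Poly^3 .
\end{equation}
If $|x_0|\le1$ and $n\ge0$, then $\|A^{-1}\|\le Ce^{-n}$, $\|A\|\le Ce^{\beta n}$, and $|P|\le C$ on $\B$.
\end{lemma}

\begin{proof}
Let $\psi_v(x)$ be the difference $\mathcal V-Df^{-1}\mathcal V$ at $\Phi_v(x)$. It is $C^\infty$, and the invariance of $E^s$ gives $a_{fv}(Df\,x)=Df_*(a_v+\psi_v)(x)$. Let $\psi^\flat_v$ be $\psi_v$ minus its Taylor polynomial of degree $3$ at $0$. With $A_j=Df^j|E^u_{f^{-j}v}$, put
\[
s_v(x)=-\sum_{j\ge1}(A_j)_*\,\psi^\flat_{f^{-j}v}(A_j^{-1}x).
\]
By \eqref{eq rates}, the $j$-th term is $O(e^{(2\beta-4)j})$ in every $C^r(\B_R)$, so the series converges. It satisfies $s_{fv}(Df\,x)=Df_*(s_v-\psi_v^\flat)(x)$. This gives \eqref{eq zoom} when $x_0=0$.

In the series for the fourth derivative of $s_v$, we may replace $\psi^\flat$ by $\psi$. As a tensor on the affine space $W^u(v)$, that derivative is therefore independent of the base point. This gives \eqref{eq zoom} when $n=0$, and the general case follows by composition. The bounds follow from \eqref{eq rates}, \eqref{eq zoom} and the uniform local boundedness of the templates.
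\end{proof}

\subsection{A zero-one law}

\begin{defi}
A \emph{relation} at $v$ is a map $\ell:E^u_v\to(\Sym^2E^u_v)^*$ in $\Poly^3$ such that $\ell\cdot\tau_v\in\Poly^9$. Let $\cR_v$ be the space of relations, and put $N_v=\{\ell(0):\ell\in\cR_v\}$.
\end{defi}

By \eqref{eq zoom}, the map
\begin{equation}\label{eq push}
\ell\longmapsto\tilde\ell,\qquad\tilde\ell(x)=\ell(x_0+A^{-1}x)\circ A_*^{-1},
\end{equation}
is an isomorphism from $\cR_v$ onto $\cR_{v'}$.

\begin{lemma}\label{lem zeroone}
The spaces $\cR_v$ form a continuous vector bundle. There is $c>0$ such that, for all $v$ and all $\ell\in\Poly^3$,
\begin{equation}\label{eq gap}
\dist(\ell\cdot\tau_v,\Poly^9)\ge c\,\dist(\ell,\cR_v).
\end{equation}
If $\ell\in\Poly^3$ and $\ell\cdot\tau_v$ is $C^\infty$ near $0$, then $\ell\in\cR_v$.
\end{lemma}

\begin{proof}
We use semicontinuity and minimality, as in \cite{TZ} and \cite[\S3]{Go}. Let $\cR_v(R)$ be the space of $\ell\in\Poly^3$ for which $\ell\cdot\tau_v$ agrees on $\B_R$ with an element of $\Poly^9$. Its dimension is upper semicontinuous in $v$, and it decreases to $\cR_v$ as $R\to\infty$. So $\dim\cR_v$ is upper semicontinuous. It is constant on unstable leaves, which are dense, so it is constant.

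The sets $\{v:\cR_v(R)=\cR_v\}$ are therefore open. They increase with $R$ and cover $SM$, so one of them is all of $SM$. Applying \eqref{eq push} with $x_0=0$ and $n$ large, we get $\cR_v(1)=\cR_v$ for every $v$. Thus the continuous family of linear maps
\[
\Poly^3\times\Poly^9\to C^0(\B),\qquad(\ell,q)\mapsto\ell\cdot\tau_v-q,
\]
has constant rank. Continuity of $\cR$ follows, and compactness gives \eqref{eq gap}.

Suppose that $\ell\cdot\tau_v$ is smooth near $0$, and take $x_0=0$. Taylor's formula and \eqref{eq zoom} give $\dist(\tilde\ell\cdot\tau_{v'},\Poly^9)=O(e^{-10n})$. The inverse of \eqref{eq push} has norm $O(e^{5\beta n})$. By \eqref{eq gap}, $\dist(\ell,\cR_v)=O(e^{(5\beta-10)n})$, which tends to $0$.
\end{proof}

\subsection{The relations are parallel}
Fix a point $v_0\in SM$ whose forward and backward $f$-orbits are both dense. The set $\Omega$ on which $\dim N_v$ is maximal is open, non-empty and $f$-invariant. It contains $v_0$, and $N$ is continuous on it. The following argument is modeled on the treatment of invariant tensors in \cite{Ka}.

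\begin{lemma}\label{lem parallel}
Let $*$ be $s$ or $u$. Suppose that near $v_0$ the bundle $N$ is uniformly $\theta$-H\"older along $W^*$, with $\theta>\beta-1$. Then $N$ is parallel along $W^*(v_0)$.
\end{lemma}

\begin{proof}
In a frame of $E^u_v$, the space $N_v$ is a point of a Grassmannian on which $GL_d(\R)$ acts algebraically. The orbit $O$ of $N_{v_0}$ is an embedded submanifold, open in its closure. By invariance and continuity, $N_v\in\bar O$ for all $v\in\Omega$. So $N_v\in O$ for $v$ near $v_0$.

Let $w\in W^s(v_0)$, and let $n\to+\infty$ along a sequence with $f^nv_0\to v_0$. By the H\"older bound, $N_{f^nw}$ is the image of $N_{f^nv_0}$ under $\Pi_{f^nv_0,f^nw}\circ g_n$, for some $g_n\in GL(E^u_{f^nv_0})$ with $\|g_n-I\|=O(e^{-\theta n})$. Hence $N_w$ is the image of $N_{v_0}$ under $\Pi_{v_0,w}\circ(Df^{-n}g_nDf^n)$. By \eqref{eq rates}, the factor in parentheses is $I+O(e^{(\beta-1-\theta)n})$, which tends to $I$. For unstable leaves, let $n\to-\infty$.
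\end{proof}

\begin{lemma}\label{lem constant}
For every $v$, the space $\cR_v$ consists of all $N_v$-valued maps in $\Poly^3$. The bundle $N$ is continuous, flow-invariant, and parallel along $W^u$.
\end{lemma}

\begin{proof}
In normal coordinates, $N_{\Phi_v(x)}=\{\ell(x):\ell\in\cR_v\}$. So $N$ is uniformly Lipschitz along $W^u$ near $v_0$. By Lemma \ref{lem parallel}, every element of $\cR_{v_0}$ is $N_{v_0}$-valued. Conversely, an $N_{v_0}$-valued map in $\Poly^3$ is, near $0$, a combination of relations with smooth coefficients. It is a relation by Lemma \ref{lem zeroone}.

So the first assertion holds on the orbit of $v_0$, and everywhere by continuity of $\cR$. It implies that $N$ is continuous and parallel along $W^u$. Together with Lemma \ref{lem zeroone}, it shows that $N_v$ is the set of constant $\ell$ for which $\ell\cdot a_v$ is smooth. This description is flow-invariant.
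\end{proof}

To compare different unstable leaves, we need to handle approximate relations.

\begin{lemma}\label{lem approx}
For every $\theta<1$ there are $r$ and $C$ with the following property. If $\ell$ and $q$ have $C^r(\B)$ norm at most $1$, and $|\ell\cdot\tau_v-q|\le\delta$ on $\B$ for some $\delta\in(0,1)$, then $\dist(\ell(0),N_v)\le C\delta^\theta$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem constant}, the contribution of the $N_v$-component of $\ell$ can be absorbed in $q$, at the cost of a constant factor in the norms. So assume that $\ell$ takes values orthogonal to $N_v$. Put $\rho=\sup_\B|\ell|$. We may assume that $\rho\ge\delta$, and then $|q|\le C\rho$. With $\epsilon=4/r$, interpolation gives
\[
\|\ell\|_{C^4}+\|q\|_{C^4}\le C\rho^{1-\epsilon}.
\]
In particular there is $x_0$ with $|\ell(x_0)|\ge\rho/2$ and $|x_0|\le1-c\rho^\epsilon$.

Apply Lemma \ref{lem template} with $n$ so large that $x_0+A^{-1}\B\subset\B$. Let $\ell_1$ be the Taylor polynomial of degree $3$ of $\ell$ at $x_0$. Replacing $\ell$ and $q$ by their Taylor polynomials, we obtain
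\[
\dist(\tilde\ell_1\cdot\tau_{v'},\Poly^9)\le\delta+C\rho^{1-\epsilon}e^{-4n}.
\]
By \eqref{eq gap}, the left side is at least $c\,\dist(\tilde\ell_1(0),N_{v'})\ge c\rho e^{-2\beta n}$.

Since $2\beta<4$, we can choose an admissible $n\le C_\beta\epsilon|\log\rho|+C$ for which the Taylor error is at most half of this lower bound. Here $C_\beta$ depends only on $\beta$. Then $\rho^{1+2\beta C_\beta\epsilon}\le C\delta$, and it remains to take $r$ large.
\end{proof}

\begin{prop}\label{prop parallel}
The bundle $N$ is parallel along $W^s$.
\end{prop}

\begin{proof}
We work in $SX$. Let $w\in W^s(v)$ be at small distance $\delta$ from $v$. Choose a smooth frame of $\mathcal V$ near $\Phi_v(\B_2)$, with bounds independent of $v$. The frame of $E^u$ which is dual to it for $d\alpha$ is $C^1$, and is uniformly $C^\infty$ along unstable leaves. In this frame, $E^s-\mathcal V$ is a $C^1$ matrix function $\mathbf a$.

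A unit vector of $N_w$ gives an identity $\ell'\cdot\mathbf a=q'$ on $\Phi_w(\B_2)$, where $\ell'$ and $q'$ are uniformly $C^\infty$. Let $\kappa:\Phi_v(\B)\to\Phi_w(\B_2)$ be the nearest point projection. It is uniformly $C^\infty$, and it moves points by $O(\delta)$ because $W^u$ is $C^1$. Hence
\[
|(\ell'\circ\kappa)\cdot\mathbf a-q'\circ\kappa|\le C\delta\quad\text{on }\Phi_v(\B).
\]
Rewriting this in terms of $\tau_v$ and applying Lemma \ref{lem approx}, we see that the given unit vector is within $C\delta^\theta$ of $N_v$. So Lemma \ref{lem parallel} applies, and $N$ is parallel along the dense leaf $W^s(v_0)$. The proposition follows by continuity.
\end{proof}

\section{From a relation to constant curvature}\label{sec free}

\begin{prop}\label{prop none}
If $N\ne0$, then $M$ has constant curvature.
\end{prop}

\begin{proof}
By Theorem \ref{thm rigid}, it suffices to show that $E^s$ is smooth. If $N=(\Sym^2E^u)^*$, then the templates are polynomials with bounded coefficients. So $E^s$ is uniformly smooth along $W^u$. It is always uniformly smooth along weak stable leaves, and Theorem \ref{thm journe} applies. We may therefore assume that $N$ is a proper subbundle. Then $d\ge2$.

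Take two unstable leaves in $SX$ with different backward endpoints, and use normal coordinates $V$ and $V'$ on them. Matching the forward endpoints defines a $C^1$ diffeomorphism
\[
\iota:V\setminus\{x_0\}\to V'\setminus\{x_0'\},\qquad\iota(x)\to x_0'\ \text{ as }x\to\infty .
\]
This is the weak stable holonomy. By Lemma \ref{lem constant} and Proposition \ref{prop parallel}, $N$ is constant in each chart and is preserved by $D\iota$. Let $H\subset GL(V')$ be the identity component of the stabilizer of $N$, and let $\mathfrak h$ be its Lie algebra. Since $V\setminus\{x_0\}$ is connected, $D\iota$ takes values in a single coset $Hg$.

We claim that $H$ is irreducible. Suppose that it preserves a proper subspace $W'\ne0$, and put $W=g^{-1}W'$. For $x\notin x_0+W$, the set $\iota(x+W)$ lies in a translate of $W'$ and accumulates at $x_0'$. So it lies in $x_0'+W'$. This is impossible, because $\iota$ is open.

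The annihilator of $N$ is a proper non-zero $H$-invariant subspace of $\Sym^2V'$. By Lemma \ref{lem rankone}, $\mathfrak h$ contains no element of rank one.

We now show that the forward endpoint map, read in the chart $V'$, is smooth on its domain. Its restriction to the unstable leaf through $w$ is a holonomy $\iota_w:E^u_w\to V'$, defined near $0$. Put $u=\iota_w\circ D\iota_w(0)^{-1}$. Then $Du(0)=I$ and $Du\in H$. Locally in $w$, the maps $Du$ have a common modulus of continuity. Let $F$ be a submersion which defines $H$ near $I$. On a ball whose radius is locally uniform in $w$, the map $u$ is a weak solution of
\[
\operatorname{div}\big(DF(I)^*F(Du)\big)=0 .
\]
The kernel of $DF(I)$ is $\mathfrak h$, which contains no matrix of rank one. So this system satisfies the Legendre--Hadamard condition near $I$. Difference quotients of $u$ solve linear elliptic systems with equicontinuous coefficients. The interior $L^q$ and Schauder estimates \cite[Chapters 4, 5, 7]{GM} then give $C^\infty$ bounds for $u$ near $0$, locally uniform in $w$.

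The forward endpoint map is constant on weak stable leaves. By Theorem \ref{thm journe}, it is a smooth submersion. As $V'$ is arbitrary, the weak stable bundle is smooth everywhere, and so is its intersection $E^s$ with $\ker\alpha$.
\end{proof}

In the absence of linear relations, there are no non-linear ones either.

\begin{prop}\label{prop free}
Suppose that the curvature is not constant. Then the graph of $E^s$ over a non-empty open subset of an unstable leaf lies in no $C^\infty$ hypersurface of the bundle of Lagrangian subspaces over that leaf.
\end{prop}

\begin{proof}
Otherwise there are $v$ and a smooth function $Q(x,a)$, with $dQ\ne0$ at $z_0=(0,\tau_v(0))$, such that $Q(x,\tau_v(x))=0$ near $0$. Since $\tau_v$ is $C^1$, we have $\partial_aQ(z_0)\ne0$.

Apply \eqref{eq zoom} with $x_0=0$ and $n$ large, and put $z(x)=(A^{-1}x,P(x))$. This is a polynomial of degree at most $3$. On $\B$ we have $A_*^{-1}\tau_{v'}=O(e^{-2n})$ and $z(x)=z_0+O(e^{-n})$. Hence
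\[
Q(z(x))+\partial_aQ(z(x))\cdot A_*^{-1}\tau_{v'}(x)=O(e^{-4n}).
\]
Expand $Q$ to order $3$ and $\partial_aQ$ to order $1$ at $z_0$. We obtain $\ell\in\Poly^3$ with
\[
\dist(\ell\cdot\tau_{v'},\Poly^9)=O(e^{-4n}),\qquad|\ell(0)|\ge ce^{-2\beta n}.
\]
By Proposition \ref{prop none} and Lemma \ref{lem constant}, $\cR=0$. For large $n$, this contradicts \eqref{eq gap}.
\end{proof}

\section{Proof of Proposition \ref{prop lower}}\label{sec lower}

\subsection{Model kernels and constant curvature}\label{sec model}
Let $\omega(a,b)$ be smooth near $(0,0)$. Its \emph{Taylor matrix of order $L$} is $(\partial_a^\sigma\partial_b^{\sigma'}\omega(0,0))$, where $\sigma$ and $\sigma'$ are multi-indices of length at most $L$.

\begin{lemma}\label{lem taylor}
There is $c>0$ such that, for large $L$, the Taylor matrix of order $L$ has rank
\begin{enumerate}
\item at least $cL^d$ for $\omega=(1-2a\cdot b+|a|^2|b|^2)^{-d}$, where $a,b\in\R^d$;
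\item at least $cL^{2d-1}$ for $\omega=\det(I-ab)^{-1}$ and for $\omega=e_1\cdot(I-ba)^{-1}e_1$, where $a,b$ are symmetric $d\times d$ matrices.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app a}. Given $L$, let $k$ be this rank, and fix an invertible $k\times k$ submatrix of the Taylor matrix. It is the limit of the corresponding matrices of divided differences, as their step $\epsilon$ tends to $0$ and their center tends to $(0,0)$. We also use the following consequence of the Cauchy--Binet formula.
\begin{itemize}
\item[$(*)$] Let $E_n$, $B_n$, $B_n'$ be matrices of fixed sizes. Suppose that the entries of $B_n$ and $B_n'$ are $O(t_n^{-1})$, and that $B_nE_nB_n'$ tends to an invertible $k\times k$ matrix. Then for large $n$, some $k\times k$ minor of $E_n$ has absolute value at least $ct_n^{2k}$.
\end{itemize}

Suppose that the curvature is constant. Use the upper half space, with $\gamma^+=0$ and $\gamma^-=\infty$. Up to functions of one variable, both kernels equal $|\xi-\eta|^{-2d}$. In the coordinates $a=\eta$ and $b=\xi/|\xi|^2$, this is the kernel of Lemma \ref{lem taylor}(1), again up to such functions. The sets $\gamma^{\pm n}U_\pm$ contain balls of radius $ce^{-ln}$ about $0$, where $l$ is the translation length. Take $\epsilon=e^{-(l+1)n}$ and $t_n=\epsilon^L$ in $(*)$. This gives $D_k(\cE,n)\ge ce^{-2(l+1)Lkn}$. Since $L\le Ck^{1/d}$, the proposition holds in this case.

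In the rest of the section, the curvature is not constant. Constants may depend on the integers $k$, $L$, $K$ unless we say otherwise, but never on $n$.

\subsection{The kernels in Darboux coordinates}
Choose Darboux coordinates $(x,y)\in\R^d\times\R^d$ on $\cO$, centered at $(\gamma^-,\gamma^+)$, in which the unstable leaf of the origin is $\{y=0\}$ and its stable leaf is $\{x=0\}$. The map $\gamma$ contracts the first and expands the second. Nearby stable and unstable leaves are graphs
\[
\Lambda=\{x=\nabla F(y)\},\qquad\Lambda'=\{y=\nabla F'(x)\},\qquad F(0)=F'(0)=0 .
\]
We write their affine volumes, which are defined up to scale, as $e^{\varrho(y)}dy$ and $e^{\varrho'(x)}dx$, with $\varrho(0)=\varrho'(0)=0$.

More generally, a \emph{plaque} is any Lagrangian graph of one of these two forms, $C^1$-close to the corresponding axis, together with a volume given up to scale. Two plaques $\Lambda,\Lambda'$ meet at a single point $(\bar x,\bar y)$, which satisfies
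\begin{equation}\label{eq meet}
|\bar x|+|\bar y|\le C(|\nabla F(0)|+|\nabla F'(0)|).
\end{equation}

\begin{lemma}\label{lem darboux}
Up to positive continuous functions of $\xi$ and of $\eta$, the kernels of $\lambda_{PS}$ and $\lambda_{vis}$ are respectively
\begin{equation}\label{eq kernels}
\exp\big(s\,[F(\bar y)+F'(\bar x)-\bar x\cdot\bar y]\big),\qquad
\frac{\exp(\varrho(\bar y)+\varrho'(\bar x))}{\det(I-\nabla^2F(\bar y)\nabla^2F'(\bar x))},
\end{equation}
where $s=\pm h$.
\end{lemma}

\begin{proof}
The bracket is the integral of $x\cdot dy$ around the quadrilateral formed by $\Lambda$, $\Lambda'$ and the two axes. The strong leaves are Legendrian, so up to sign this integral is the temporal distance of the quadrilateral. That distance is twice the alternating sum of the four Gromov products; see \cite{Ha}. This gives the first formula.

For the second, use $\eta=\nabla F(0)$ and $\xi=\nabla F'(0)$ as $C^1$ coordinates. Differentiating $\bar x=\nabla F(\bar y)$ and $\bar y=\nabla F'(\bar x)$ gives
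\[
\det\frac{\partial(\bar x,\bar y)}{\partial(\eta,\xi)}=\frac{J(\bar y)J'(\bar x)}{\det(I-\nabla^2F(\bar y)\nabla^2F'(\bar x))},
\]
where $J=\det\partial_\eta\nabla F$ and $J'=\det\partial_\xi\nabla F'$. The volume $J\,dy$ on $\Lambda$ is the quotient of the symplectic volume by a holonomy-invariant transverse volume. Like the affine volume, it depends continuously on the leaf and is preserved by the flow up to scale. Two points of a stable leaf approach each other under the flow, so the ratio of the two volumes is constant on each leaf. Hence $J=e^\varrho$, and likewise $J'=e^{\varrho'}$.
\end{proof}

We take \eqref{eq kernels} as the definition of $\cE(\Lambda,\Lambda')$ for arbitrary plaques.

\subsection{Artificial leaves}
A \emph{contact element} is a point of $\cO$ together with a Lagrangian subspace of its tangent space. The notation $\gamma^n\Lambda$ and $\gamma^{-n}\Lambda'$ refers to the local graph transform, with the transported volume.

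\begin{lemma}\label{lem fake}
There is $A_0>0$ such that the following holds for all $k,K\ge1$. There are families $\mathcal F$ and $\mathcal F'$ of uniformly $C^\infty$ plaques, and points $z_n\to0$, such that:
\begin{enumerate}
\item for $\Lambda_1,\dots,\Lambda_k\in\mathcal F$ and $\Lambda'_1,\dots,\Lambda'_k\in\mathcal F'$,
\[
\big|\det\big(\cE(\gamma^n\Lambda_j,\gamma^{-n}\Lambda'_i)\big)\big|\le C\big(D_k(\cE,n)+e^{-Kn}\big);
\]
\item for large $n$, the contact elements of the plaques in $\gamma^n\mathcal F$ fill a ball of radius $e^{-A_0n}$. Its center is an element at $z_n$ whose subspace tends to $\{x=0\}$. The same holds for $\gamma^{-n}\mathcal F'$, with $\{y=0\}$ in place of $\{x=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Jets.} Consider the stable-type plaques at their intersection with $\{y=0\}$. Let $\cJ$ be the space of their $K$-jets, together with the $(K-1)$-jets of their volumes. Its coordinates are the Taylor coefficients of $F$ up to order $K+1$ and of $\varrho$ up to order $K-1$. Let $\cJ_1$ be the space of their contact elements over $\{y=0\}$, and let $\pi:\cJ\to\cJ_1$ be the projection.

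The map $\gamma$ induces local diffeomorphisms $\Psi$ of $\cJ$ and $\Psi_1$ of $\cJ_1$, which fix the jet of the stable leaf of the origin. Their linearizations are block triangular. Each diagonal block acts on jets of functions vanishing at $0$, by composition with the contraction $\gamma^{-1}|\{x=0\}$. So all eigenvalues have modulus at most $e^{-2}$.

By Sternberg's theorem \cite{St}, there are smooth coordinates in which $\Psi$ and $\Psi_1$ are polynomial and contain only resonant terms. Their iterates then have bounded degree, with coefficients $O(e^{C|n|})$, for all $n\in\mathbb Z$. In these coordinates $\pi$ is also polynomial. Indeed, $\pi=\Psi_1^{-n}\circ\pi\circ\Psi^n$. Replacing the middle factor by a Taylor polynomial of high degree shows that $\pi$ is a uniform limit of polynomials of bounded degree.

\emph{The families.} Let $S\subset\cJ$ be the set of jets of the true stable leaves whose endpoints lie in a small neighborhood of $\gamma^+$ inside $U_+$. Let $Z$ be the intersection of the real Zariski closure of $S$ with a small ball containing $S$. The set $\pi(Z)$ is semialgebraic, and it contains the graph of $E^s$ over an open piece of an unstable leaf.

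If $\pi(Z)$ had empty interior, it would be a finite union of smooth submanifolds of positive codimension. By Baire's theorem, one of them would contain the graph over a smaller open piece, contrary to Proposition \ref{prop free}. So $\pi(Z)$ has interior. By semialgebraic choice and generic smoothness \cite{BCR}, the map $\pi|Z$ has a smooth section over a closed ball of $\cJ_1$. For $\sigma$ in this ball, let $\Lambda_\sigma$ be the plaque whose functions $F$ and $\varrho$ are the polynomials specified by the section. These plaques form $\mathcal F$. We construct $\Psi'$, $S'$, $Z'$ and $\mathcal F'$ in the same way, using the flip.

\emph{Proof of (1).} By the inclination lemma, the iterates of these plaques and of the true leaves are uniformly $C^\infty$, and they converge to the axes. Their volumes are also uniformly $C^\infty$, by the usual distortion estimate for contractions. By \eqref{eq meet}, the $n$-th iterates meet at distance $O(e^{-n})$ from the origin. So if we replace them by the polynomial plaques with the same jets, then \eqref{eq kernels} changes by $O(e^{-Kn})$. Thus
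\[
\cE(\gamma^n\Lambda,\gamma^{-n}\Lambda')=\widehat\cE(\Psi^n\mathbf j,\Psi'^n\mathbf j')+O(e^{-Kn}),
\]
where $\mathbf j,\mathbf j'$ are the jets of $\Lambda,\Lambda'$, and $\widehat\cE$ is a fixed smooth function.

Replace $\widehat\cE$ by its Taylor polynomial of degree $K$ in the Sternberg coordinates. Up to $O(e^{-Kn})$, the determinant in (1) is then a polynomial in the $2k$ jets, of degree bounded independently of $n$. On $S^k\times S'^k$ this polynomial is $O(D_k(\cE,n)+e^{-Kn})$. A polynomial which vanishes on $S^k\times S'^k$ vanishes on $Z^k\times Z'^k$. On a finite-dimensional space of polynomials, the supremum over the second set is therefore at most a constant times the supremum over the first. This proves (1).

\emph{Proof of (2).} Fix plaques $\Lambda_{\sigma_0}\in\mathcal F$ and $\Lambda'_{\sigma_0'}\in\mathcal F'$ with interior parameters. Let $z_n$ be the intersection point of their $n$-th iterates. Consider the map which sends $(\sigma,y)$ to the contact element of $\Lambda_\sigma$ over $y$. It preserves the coordinate $y$ and is the identity for $y=0$, so it is a local diffeomorphism at $(\sigma_0,0)$.

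The point $\gamma^{-n}z_n$ lies on $\Lambda_{\sigma_0}$, and its $y$-coordinate tends to $0$. Hence the contact elements of $\mathcal F$ fill a ball of fixed radius about the element of $\Lambda_{\sigma_0}$ at this point. The points $\gamma^{-i}z_n$, $0\le i\le n$, stay in the chart. So (2) holds once $e^{A_0}$ exceeds the Lipschitz constants of $\gamma^{\pm1}$ on contact elements over the chart. This condition does not involve $k$ or $K$.
\end{proof}

\subsection{Concluding the proof}
Write $z_n=(x_n,y_n)$. Let $a_n,b_n\to0$ be the slopes of the two central elements in Lemma \ref{lem fake}(2). Given $L$, put
\[
\epsilon=e^{-(A_0+1)n},\qquad\delta=\epsilon^{2L+1}.
\]
Let $a=a_n+O(\epsilon)$ and $b=b_n+O(\epsilon)$ be symmetric matrices, and let $u,w\in\{0,\pm e_1\}$. By Lemma \ref{lem fake}(2), there are plaques in $\gamma^n\mathcal F$ and in $\gamma^{-n}\mathcal F'$ with
\[
\nabla F(y_n)=x_n+\delta u,\quad\nabla^2F(y_n)=a,\qquad
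\nabla F'(x_n)=y_n+\delta w,\quad\nabla^2F'(x_n)=b .
\]
We choose one plaque for each $(a,u)$, and one for each $(b,w)$.

For $\lambda_{vis}$, take $u=w=0$. All the plaques pass through $z_n$. After division by $e^{\varrho(y_n)}$ and $e^{\varrho'(x_n)}$, the kernel is exactly $\omega(a,b)=\det(I-ab)^{-1}$.

For $\lambda_{PS}$, the bracket in \eqref{eq kernels} is the critical value of $F(y)+F'(x)-x\cdot y$. Expanding at $z_n$, we find that it equals
\[
F(y_n)+F'(x_n)-x_n\cdot y_n+\delta^2q(u,w)+O(\delta^3),
\]
where $q$ is a quadratic form whose mixed part is $u\cdot(I-ba)^{-1}w$. The first three terms contribute bounded factors, each depending on at most one plaque. Dividing by them leaves $1+s\delta^2q(u,w)+O(\delta^3)$. Take the alternating sum over $u=\pm e_1$ and $w=\pm e_1$, and divide by $4s\delta^2$. The result is
\[
\omega(a,b)+O(\delta),\qquad\omega(a,b)=e_1\cdot(I-ba)^{-1}e_1 .
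\]

In both cases, let $k$ be the rank of the Taylor matrix of $\omega$ of order $L$. Form divided differences of step $\epsilon$ at $(a_n,b_n)$. The error $O(\delta)$ contributes $O(\delta\epsilon^{-2L})$, which tends to $0$. So $(*)$ applies with $t_n=\delta\epsilon^L$, and some determinant in Lemma \ref{lem fake}(1) is at least $c\epsilon^{(6L+2)k}$.

The integer $k$ does not depend on $K$, so we may take $K>(A_0+1)(6L+2)k$. For large $n$ we get
\[
D_k(\cE,n)\ge c\,e^{-(A_0+1)(6L+2)kn}.
\]
By Lemma \ref{lem taylor}(2), $L\le Ck^{1/(2d-1)}$ with $C$ independent of $L$. This proves Proposition \ref{prop lower}. \qed

\section{Proof of Proposition \ref{prop upper}}\label{sec upper}

In this section, constants are independent of $k$, $m$ and $n$. For the random walk, put $\Sigma=\{o\}\cup\operatorname{supp}\mu\cup(\operatorname{supp}\mu)^{-1}$ and
\[
|\nabla\psi|(z)=\max_{s\in\Sigma}|\psi(zs)-\psi(z)|.
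\]

\subsection{Crossing one layer}
A \emph{cutoff} is a function with values in $[0,1]$, which is Lipschitz in the Brownian case. We write $\psi'\prec\psi$ if $\psi=1$ wherever $\psi'>0$. For a harmonic function $u$, put
\[
\|u\|_\psi=\|\nabla(\psi u)\|_{L^2(X)}\qquad\text{or}\qquad\|u\|_\psi=\|u\|_{\ell^2(\{\psi=1\}\Sigma)}
\]
in the two cases. In the Brownian case, we consider only $u$ for which $u$ and $\nabla u$ are square integrable on $\operatorname{supp}\psi$. Given harmonic functions $u_1,\dots,u_k$, let $V(\psi)$ be the square root of their Gram determinant for this seminorm.

\begin{lemma}\label{lem layer}
If $\psi'\prec\psi$ and all $\|u_j\|_\psi$ are finite, then
\[
V(\psi')\le\big(Ck^{-1/p}\|\nabla\psi'\|_p\big)^k\,V(\psi).
\]
\end{lemma}

\begin{proof}
The product of the $k$ largest singular values of an operator $T$ is at most $(k^{-1/p}\|T\|_{S_p})^k$, where $S_p$ is the Schatten class. So it suffices to find a linear isometry $u\mapsto\hat u$ from $\|\cdot\|_\psi$ into $L^2$, and an operator $T$, such that
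\[
\|u\|_{\psi'}\le\|T\hat u\|_2,\qquad\|T\|_{S_p}\le C\|\nabla\psi'\|_p .
\]

For the random walk, harmonicity gives
\begin{equation}\label{eq comm}
\cL(\psi'u)(z)=\sum_s\mu(s)\big(\psi'(z)-\psi'(zs)\big)u(zs).
\end{equation}
Since $\psi'u\in\ell^2$ and $\cL$ is invertible, $\|\psi'u\|_2\le C\||\nabla\psi'|u\|_2$. On $\{\psi'=1\}\Sigma$ we have $\psi'+|\nabla\psi'|\ge1$. Therefore $\|u\|_{\psi'}\le C\||\nabla\psi'|u\|_2$. The function $|\nabla\psi'|$ is supported in $\{\psi=1\}\Sigma$. We let $\hat u$ be the restriction of $u$ to this set, and let $T$ be multiplication by $C|\nabla\psi'|$.

For Brownian motion, integration by parts gives the Caccioppoli identity
\[
\|\nabla(\psi'u)\|_2=\||\nabla\psi'|u\|_2=\||\nabla\psi'|\psi u\|_2 .
\]
Take $\hat u=\cL^{1/2}(\psi u)$ and $T=|\nabla\psi'|\cL^{-1/2}$. As $p>2$, the Araki--Lieb--Thirring inequality \cite{Ar} gives
\[
\|T\|_{S_p}^p\le\operatorname{tr}\big(|\nabla\psi'|^{p/2}\cL^{-p/2}|\nabla\psi'|^{p/2}\big)\le\sup_z\cL^{-p/2}(z,z)\,\|\nabla\psi'\|_p^p .
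\]
On the diagonal, the heat kernel is $O(t^{-(d+1)/2})$ for $t\le1$ and decays exponentially for $t\ge1$. Since $p>d+1$, the supremum is finite.
\end{proof}

\subsection{Choosing the layers}
Fix a non-trivial $\gamma\in\pi_1(M)$. Take a smooth $[0,1]$-valued function of the direction from $o$, which equals $1$ near the direction of $\gamma^-$ and $0$ near that of $\gamma^+$. Multiply it by a radial cutoff which vanishes near $o$ and equals $1$ outside the unit ball. The result $\chi$ is continuous on $\bar X$. Since the curvature is at most $-1$, we have $|\nabla\chi|(z)\le Ce^{-\dist(o,z)}$. As $p>h$, it follows that $\|\nabla\chi\|_p<\infty$ in both cases.

Choose $U_\pm$ so that $\chi=1$ near $U_-$ and $\chi=0$ near $U_+$ in $\bar X$. Put $\chi_t=\chi\circ\gamma^{-t}$ for $t\in\mathbb Z$. After replacing $\gamma$ by a power, its translation length is at least $2$, and $\chi_{t-1}\prec\chi_t$ for all $t$.

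Given $m\ge1$, we cut each $\chi_t$ into $m$ layers:
\[
\psi_{t,l}=\min\big(1,\max(0,m\chi_t-l)\big),\qquad0\le l<m .
\]
Then $\psi_{t,l+1}\prec\psi_{t,l}$ and $\psi_{t-1,0}\prec\psi_{t,m-1}$. The functions $\psi_{t,l}$ are non-decreasing in $\chi_t$, and their sum is $m\chi_t$. Hence $\sum_l\|\nabla\psi_{t,l}\|_p^p\le Cm^p$.

By Lemma \ref{lem layer} and the inequality of arithmetic and geometric means, crossing the $m$ layers of $\chi_t$ multiplies $V$ by at most
\[
(Cm^{p-1}/k)^{km/p}.
\]
For large $k$, we can choose $m\ge ck^{1/(p-1)}$ so that this factor is at most $e^{-km}$. Let $t$ run from $n-1$ down to $-n+1$, and put $\psi=\psi_{-n+1,m-1}$. We obtain
\begin{equation}\label{eq volume}
V(\psi)\le e^{-(2n-1)km}\,V(\chi_n),\qquad\chi_{-n}\prec\psi .
\end{equation}

\subsection{The two ends}
Let $\xi_i\in\gamma^{-n}U_-$ and $\eta_j\in\gamma^nU_+$, and put $o_\pm=\gamma^{\pm n}o$. Define
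\[
u_j=\frac{\cK(\cdot,\eta_j)}{\cK(o_+,\eta_j)},\qquad
\zeta_i(u)=\lim_{x\to\xi_i}\frac{u(x)}{G(x,o_-)} .
\]
By (G2), the functionals $\zeta_i$ are defined on the span of the $u_j$. By Harnack's inequality, the matrices $(\zeta_i(u_j))$ and $(\Theta(\xi_i,\eta_j))$ differ by row and column factors lying between $e^{-Cn}$ and $e^{Cn}$.

Translating (G1) by $\gamma^n$ gives $u_j\le CG_1(\cdot,o_+)$ on any fixed bounded neighborhood of $\operatorname{supp}\chi_n$. In the Brownian case, the gradient estimate for positive harmonic functions also gives $|\nabla u_j|\le Cu_j$. Hence $\|u_j\|_{\chi_n}\le C$, and $V(\chi_n)\le C^k$.

Let $u$ be in the span of the $u_j$, and let $x$ be close to $\xi_i$. Then $u(x)=(G\cL(\chi_{-n}u))(x)$. For the random walk we expand this by \eqref{eq comm}. For Brownian motion it reads
\[
u(x)=\int_X\big(u\,\nabla G(x,\cdot)-G(x,\cdot)\,\nabla u\big)\cdot\nabla\chi_{-n}.
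\]
By (G1), on the support of $|\nabla\chi_{-n}|$ the function $G(x,\cdot)$ is at most $CG(x,o_-)G_1(o_-,\cdot)$. In the Brownian case the same bound holds for its gradient, and $\|\psi u\|_2\le C\|u\|_\psi$. Since $\chi_{-n}\prec\psi$, the Cauchy--Schwarz inequality gives $|\zeta_i(u)|\le C\|u\|_\psi$.

By Hadamard's inequality, $|\det(\zeta_i(u_j))|\le C^kV(\psi)$. Together with \eqref{eq volume}, this yields
\[
D_k(\Theta,n)\le e^{Ckn-(2n-1)km}.
\]
Since $m\ge ck^{1/(p-1)}$, Proposition \ref{prop upper} follows. \qed

\appendix

\section{}\label{app a}

\begin{proof}[Proof of Lemma \ref{lem taylor}]
We use the expansion of Faraut and Kor\'anyi \cite[Theorem 3.8]{FK}. Consider an irreducible bounded symmetric domain of rank $r$, with root multiplicity $\mathsf a$ and generic norm $\mathsf h$. The polynomials decompose into irreducible pieces $\mathcal P_{\mathbf m}$, indexed by partitions $\mathbf m=(m_1,\dots,m_r)$ and homogeneous of degree $|\mathbf m|$. If $K_{\mathbf m}$ is the reproducing kernel of $\mathcal P_{\mathbf m}$ for the Fischer inner product, then
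\[
\mathsf h^{-t}=\sum_{\mathbf m}(t)_{\mathbf m}K_{\mathbf m},\qquad
(t)_{\mathbf m}=\prod_{j=1}^r\prod_{i=0}^{m_j-1}\Big(t-\frac{\mathsf a(j-1)}2+i\Big).
\]
For any convergent sum $\sum c_{\mathbf m}K_{\mathbf m}$, the rank of the Taylor matrix of order $L$ is the sum of $\dim\mathcal P_{\mathbf m}$ over those $\mathbf m$ with $|\mathbf m|\le L$ and $c_{\mathbf m}\ne0$.

(1) For $d\ge3$, take the Lie ball. Here $r=2$, $\mathsf a=d-2$ and $\mathsf h=1-2a\cdot b+|a|^2|b|^2$. All the coefficients $(d)_{\mathbf m}$ are positive, so the Taylor matrices are invertible. The same is true for $d=1$, where $\omega=(1-ab)^{-2}$. It is also true for $d=2$, where $\omega=(1-a\bar b)^{-2}(1-\bar ab)^{-2}$ in complex notation.

(2) Take the symmetric matrices. Here $r=d$, $\mathsf a=1$ and $\mathsf h=\det(I-ab)$. The space $\mathcal P_{\mathbf m}$ has the dimension of the $GL_d$-module of highest weight $2\mathbf m$.

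Let $\mathbf m\ne0$ have at most two non-zero parts. Then $(1)_{\mathbf m}\ne0$, and $(t)_{\mathbf m}$ has a simple zero at $t=0$. So $K_{\mathbf m}$ occurs in $\det(I-ab)^{-1}$ and in
\[
-\log\det(I-ab)=\sum_{j\ge1}j^{-1}\operatorname{tr}\big((ab)^j\big).
\]
Comparing homogeneous parts, it also occurs in $\operatorname{tr}\big((I-ba)^{-1}\big)$. The $d$ diagonal entries of $(I-ba)^{-1}$ have Taylor matrices of equal rank, which is thus at least $1/d$ times the rank for the trace.

For $d\ge2$, Weyl's formula gives $\dim\mathcal P_{\mathbf m}\ge cL^{2d-3}$ when $m_2$ and $m_1-m_2$ lie between $L/6$ and $L/3$. There are at least $cL^2$ such partitions, so the rank is at least $cL^{2d-1}$. For $d=1$, the rank is $L+1$.
\end{proof}

\section{}\label{app b}

The following lemma is contained in Cartan's classification of linear Lie algebras of infinite type. We give a direct proof.

\begin{lemma}\label{lem rankone}
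Let $H\subset GL(V)$ be a connected Lie group acting irreducibly on a real vector space $V$. If its Lie algebra contains an element of rank one, then $H$ acts irreducibly on $\Sym^2V$.
\end{lemma}

\begin{proof}
The conjugates of the given element have the form $Y_g(z)=k_g(z)u_g$, where $u_g\in V$ and $k_g\in V^*$ are analytic in $g\in H$. By irreducibility, the $u_g$ span $V$ and the $k_g$ span $V^*$. So for each $z\ne0$, we have $k_g(z)\ne0$ on an open dense subset of $H$.

Let $S\subset\Sym^2V$ be invariant and non-zero. The elements $Y_g$ act as derivations. For $q\in S\setminus\{0\}$, the tensor $Y_gq$ is the product of $u_g$ with the contraction of $q$ by $k_g$, and it is non-zero for some $g$. So $S$ contains a product $zz'\ne0$. We have
\[
Y_g^2(zz')-k_g(u_g)Y_g(zz')=2k_g(z)k_g(z')\,u_g^2 .
\]
Thus $u_g^2\in S$ for a dense set of $g$, and hence for all $g$. Finally, $Y_{g'}(u_g^2)=2k_{g'}(u_g)\,u_gu_{g'}$. So $S$ contains all the products $u_gu_{g'}$, and these span $\Sym^2V$.
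\end{proof}

\end{document}
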